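\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\QCSP}{\mathrm{QCSP}}
\newcommand{\CSP}{\mathrm{CSP}}
\newcommand{\SCSP}{\mathrm{SCSP}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Dual}{\textsc{Dual}}
\newcommand{\PP}{\ensuremath{\mathsf{P}}}
\newcommand{\NP}{\ensuremath{\mathsf{NP}}}
\newcommand{\coNP}{\ensuremath{\mathsf{coNP}}}
\newcommand{\NL}{\ensuremath{\mathsf{NL}}}
\newcommand{\DP}{\ensuremath{\mathsf{DP}}}
\newcommand{\Pspace}{\ensuremath{\mathsf{Pspace}}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\X}{\mathrm{X}}
\newcommand{\AAA}{\mathbb{A}}
\renewcommand{\phi}{\varphi}

\title{QCSP on Reflexive Semicomplete Digraphs}
\author{Claude}
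\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for every finite template $\B$ there is a reflexive semicomplete digraph $\HH$ such that the Quantified Constraint Satisfaction Problems $\QCSP(\HH)$ and $\QCSP(\B)$ are logspace equivalent. These digraphs also capture every surjective CSP, up to polynomial-time Turing equivalence. For one of them, $\QCSP(\HH)$ is polynomial-time equivalent to monotone duality. Under the Exponential Time Hypothesis this problem has complexity $N^{\Theta(\sqrt{\log N/\log\log N})}$, and is neither in \PP, nor \NP-hard, nor \coNP-hard. So, under that hypothesis, the QCSP dichotomy for reflexive semicomplete digraphs sought by Larose, Markovi\'c, Martin, Paulusma, Smith and \v{Z}ivn\'y does not exist.
\end{abstract}

\section{Introduction}

Fix a finite relational structure $\B$, the \emph{template}. The \emph{Quantified Constraint Satisfaction Problem} $\QCSP(\B)$ asks whether $\B$ satisfies a given sentence built from atoms by conjunction and both quantifiers. Without the universal quantifier we obtain the \emph{Constraint Satisfaction Problem} $\CSP(\B)$, which is always in \PP\ or \NP-complete \cite{Bu17,Zh20}. Long before that dichotomy was proved, Feder and Vardi \cite{FV98} showed that digraphs already account for all CSPs. Their reduction was sharpened to a logspace equivalence in \cite{BDJN15}, and the retraction problems of reflexive graphs are equally general \cite{FH98}.

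Less is understood about the QCSP. Besides the cases that are in \PP, \NP-complete or \Pspace-complete, Zhuk and Martin \cite{ZM22} found templates complete for \coNP, \DP\ and $\Theta_2^{\mathsf P}$. Zhuk \cite{Zh24} added $\Pi_2^{\mathsf P}$ and proved that every QCSP is in $\Pi_2^{\mathsf P}$ or \Pspace-complete. He asked whether these seven classes are the only ones, and in particular whether every QCSP is in \PP, \NP-hard or \coNP-hard. The Feder--Vardi reduction does not carry over to the QCSP, because universal variables may take their values among the auxiliary vertices of the encoding.

Two related problems will be relevant. In the \emph{retraction} problem $\CSP^c(\B)$ some variables have prescribed values. In the \emph{surjective CSP}, $\SCSP(\B)$, the solution must use every element of $\B$; see the survey \cite{BKM12}. Retraction is classified by the CSP dichotomy, but the surjective CSP is not \cite{Zh21}. How the surjective CSP relates to the QCSP is a question raised in \cite{LMMPSZ}.

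For semicomplete digraphs all these problems have so far behaved well, as the first two rows of Table~\ref{tab:context} show. The QCSP has a trichotomy on irreflexive semicomplete digraphs \cite{DMM17}. On reflexive tournaments it is in \NL\ or \NP-hard, by the theorem of Larose, Markovi\'c, Martin, Paulusma, Smith and \v{Z}ivn\'y \cite{LMMPSZ}. They proposed finding a dichotomy for reflexive semicomplete digraphs as a next step. We show that this step contains the whole classification problem: \emph{every} QCSP is logspace equivalent to the QCSP of a reflexive semicomplete digraph, and the same holds for retraction. We then show that every surjective CSP appears among these QCSPs, and so does the problem of testing monotone Boolean functions for duality. Under the Exponential Time Hypothesis (ETH), duality testing is of intermediate complexity \cite{FK96,KKW26}. Thus, under ETH, the proposed dichotomy fails, and Zhuk's question has a negative answer already on this class of digraphs.

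\begin{table}[h]
\centering\small
\begin{tabular}{|p{2.6cm}|p{3.2cm}|p{2.2cm}|p{2.4cm}|p{2.4cm}|}
\hline
 & QCSP & CSP & Surjective CSP & Retraction\\ \hline
irreflexive semicomplete & trichotomy \cite{DMM17} & dichotomy \cite{BHM88} & dichotomy \cite{BHM88} & dichotomy \cite{BHM88}\\ \hline
reflexive tournaments & dichotomy \cite{LMMPSZ} & trivial & dichotomy \cite{LMP19} & dichotomy \cite{La06}\\ \hline
reflexive semicomplete & \textbf{universal; no dichotomy under ETH} & trivial & not treated here & \textbf{universal}\\ \hline
\end{tabular}
\caption{The results of this paper (in bold) and earlier work. ``Universal'' means that every problem of that column, over any template, occurs up to logspace equivalence.}
\label{tab:context}
\end{table}

In Section~\ref{s-univ} we prove universality. Universal variables serve there as substitutes for constants, as they do in \cite{CMM15,LMMPSZ}, and as in \cite{Ma11} we control other variables by placing universal ones far apart. The difficulty is that the universal player decides which variables play this role, and such decisions can make a QCSP harder. Our digraph ensures that in a true sentence each piece of the simulation sees only boundedly many of these variables. The decisions can then be enumerated.

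In Section~\ref{s-id} we find templates for monotone duality and for the surjective CSP, by way of identities in finite algebras. We use an extra element meaning ``undefined'', an idea taken from the \coNP-complete template of \cite{ZM22}. Circuits over finite algebras were earlier proposed as a source of intermediate problems, under additional conjectures, in \cite{IKK20}. In Section~\ref{s-final} we state the main theorem and some consequences.

\section{Preliminaries}

Let $[k]=\{1,\ldots,k\}$. A digraph is \emph{reflexive} if every vertex has a loop. It is \emph{semicomplete} if any two distinct vertices are joined by an edge in at least one direction. All walks in digraphs are directed. Templates have finitely many relations and at least two elements, and $B$ denotes the domain of $\B$.

An instance of $\QCSP(\B)$ is a prenex sentence whose quantifier-free part is a conjunction of atoms. We allow equality atoms, which can be removed in logspace as follows. Compute the classes of variables linked by equalities \cite{Re08}. If a class contains a universal variable that is not its first-quantified member, the sentence is false. Otherwise replace each variable by the first-quantified member of its class.

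An instance of $\CSP^c(\B)$ is a conjunction of atoms with a \emph{precolouring} of some variables by elements of $B$. The question is whether the precolouring extends to a solution. Equalities can again be removed in logspace. For a digraph $\HH$ this is the problem $\HH$-\textsc{Retraction}. An instance of $\SCSP(\B)$ is a set of variables with a conjunction of atoms in the relations of $\B$, and the question is whether some solution is surjective. By trying all choices of one variable for each element of $B$, we obtain a polynomial-time Turing reduction from $\SCSP(\B)$ to $\CSP^c(\B)$.

A \emph{play} for a sentence is an assignment to its universal variables. A \emph{strategy} gives the value of each existential variable as a function of the universal variables quantified before it. It is \emph{winning} if it satisfies all atoms against every play. A sentence is true exactly when it has a winning strategy.

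Let $\phi$ be an equality-free sentence over a digraph $\HH$. For a variable $v$ and a play $\sigma$, let the \emph{node} $v^\sigma$ be the pair consisting of $v$ and the restriction of $\sigma$ to the universal variables quantified no later than $v$. The \emph{unfolding} of $\phi$ is the digraph on these nodes with an edge from $v^\sigma$ to $z^\sigma$ for every atom $E(v,z)$ and every play $\sigma$. For universal $x$ we precolour $x^\sigma$ by $\sigma(x)$. Extending this precolouring to a homomorphism to $\HH$ is the same as giving a winning strategy. We will use the following immediate property.
\begin{quote}
$(\dagger)$ Let $w$ be a universal variable. If all nodes of a walk in the unfolding belong to variables quantified no earlier than $w$, then they all record the same value for $w$.
\end{quote}

The \emph{monotone duality} problem \Dual\ takes a DNF and a CNF, both without negations, and asks whether they define the same Boolean function. Equivalently, it asks whether the minimal edges of one hypergraph are the minimal transversals of another. ETH asserts that 3-SAT on $n$ variables cannot be solved in time $2^{\varepsilon n}$ for some $\varepsilon>0$. We write $N$ for the input size and $\tau(N)=\sqrt{\log N/\log\log N}$. We need three known results.

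\begin{lemma}[\cite{FK96,EGR26,KKW26}]\label{l-dual}
\Dual\ can be solved deterministically in time $N^{o(\log N)}$ \cite{FK96}, and indeed in time $N^{O(\tau(N))}$ \cite{EGR26}. Under ETH it cannot be solved in time $N^{o(\tau(N))}$ \cite{KKW26}.
\end{lemma}

\begin{lemma}[\cite{JCG97}]\label{l-semi}
If every relation of $\B$ is preserved by one semilattice operation, then $\CSP^c(\B)$ is in \PP.
\end{lemma}

\begin{lemma}[\cite{BBCJK,ZM22,Zh24}]\label{l-known}
For each of \NP, \coNP, \DP, $\Theta_2^{\mathsf P}$, $\Pi_2^{\mathsf P}$ and \Pspace\ there is a template whose QCSP is complete for that class. In the case of \Pspace, the template can be chosen so that its relations are preserved by a semilattice operation.
\end{lemma}

\section{The Proof of Universality}\label{s-univ}

Throughout this section $\B$ is a fixed template. We may assume that equality is one of its relations. Let $k$ be the largest arity of a relation of $\B$. We first define the digraph and determine when a precolouring extends to a homomorphism into it. The two reductions for the QCSP are Propositions~\ref{p-forward} and~\ref{p-back}, and they lead to Corollary~\ref{c-univ}.

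\subsection{The Layered Digraph}

We use the following list of \emph{rules}. Each is a formula $\theta(b,\mathbf a)$ over $\B$, where $\mathbf a=(a_1,\ldots,a_k)$.
\begin{itemize}
\item For $i\in[k]$, the rule $\theta_i$ is $b=a_i$.
\item For each relation $R$ of $\B$, of arity $p$, the rule $\theta_R$ is $R(a_1,\ldots,a_p)$.
\item The rules $\theta_\exists$ and $\theta_\forall$ are two copies of $b=a_1\wedge\cdots\wedge b=a_k$.
\end{itemize}
Let $n$ be the number of rules plus three, and fix a bijection $\lambda$ from the rules to $\{3,\ldots,n-1\}$. A simple undirected graph \emph{triggers} $\theta$ if it contains a cycle of length $\lambda(\theta)$.

Let $S$ be a set of $n+1$ elements, called \emph{tops}. A \emph{pattern} is a simple undirected graph whose vertex set is a \emph{proper} subset of $S$. It is \emph{full} if it has $n$ vertices. We write $\Gamma'\subseteq\Gamma$ if $\Gamma'$ is a subgraph of $\Gamma$, not necessarily induced. The vertices of the digraph $\HH=\HH(\B)$ form five disjoint layers:
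\begin{align*}
V_4&=S,\\
V_3&=\{u_3\}\cup\{\Gamma:\Gamma\text{ is a pattern and a complete graph}\},\\
V_2&=\{u_2\}\cup\{(\Gamma,\mathbf a):\Gamma\text{ is a pattern},\ \mathbf a\in B^k\},\\
V_1&=\{u_1\}\cup\{(\Gamma,b):\Gamma\text{ is a pattern},\ b\in B\},\\
V_0&=\{u_0\}\cup B.
\end{align*}
A vertex $v\in V_j$ has \emph{height} $h(v)=j$. All vertices other than $u_0,\ldots,u_3$ are \emph{ordinary}. Every ordinary vertex of positive height has a pattern, where the pattern of a top $s$ is the one-vertex graph on $s$. Every ordinary vertex of height at most two has a \emph{label}, in $B$ or $B^k$, where the label of $b\in V_0$ is $b$.

There is an edge $(v,v')$ whenever $h(v')\le h(v)$. Hence $\HH$ is reflexive and semicomplete. All other edges go up by exactly one layer and are called \emph{rising}. They are the edges from $u_j$ to every vertex of $V_{j+1}$, together with the following edges between ordinary vertices.
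\begin{itemize}
\item[(E0)] From $b'\in V_0$ to $(\Gamma,b)\in V_1$, unless $\Gamma$ is full, $\Gamma$ triggers $\theta_\forall$ and $b\ne b'$.
\item[(E1)] From $(\Gamma,b)\in V_1$ to $(\Gamma',\mathbf a)\in V_2$ if $\Gamma'\subseteq\Gamma$ and, in case $\Gamma'$ is full, $\theta(b,\mathbf a)$ holds for every rule $\theta$ that $\Gamma$ triggers.
\item[(E2)] From $(\Gamma,\mathbf a)\in V_2$ to $\Gamma'\in V_3$ if $\Gamma'\subseteq\Gamma$.
\item[(E3)] From $\Gamma\in V_3$ to $s\in V_4$ if $s$ is a vertex of $\Gamma$.
\end{itemize}
The next lemma is immediate from the definition.

\begin{lemma}\label{l-rise}
A walk in $\HH$ from $v$ to $v'$ has length at least $h(v')-h(v)$. If equality holds and $v$ is ordinary, then all its edges are rising, all its vertices are ordinary, and each pattern on it contains all later ones.
\end{lemma}

\subsection{Extending a Precolouring}

Let $\X$ be a digraph in which some vertices, the \emph{terminals}, are precoloured by a map $c$ into $V(\HH)$. For a terminal $x$ write $h(x)=h(c(x))$. A \emph{thread} is a walk of positive length whose ends are terminals and whose interior vertices are not. A thread from $x$ to $w$ of length $l$ is \emph{steep} if $l<h(w)-h(x)$. It is \emph{taut} if $l=h(w)-h(x)$ and $c(x)$ is ordinary. Let $\X^\circ$ consist of the vertices and edges of the taut threads.

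\begin{lemma}\label{l-taut}
The precolouring extends to a homomorphism from $\X$ to $\HH$ if and only if no thread is steep and its restriction to $\X^\circ$ extends to a homomorphism from $\X^\circ$ to $\HH$.
\end{lemma}
\begin{proof}
The conditions are necessary by Lemma~\ref{l-rise}. Suppose they hold, and let $f$ be the homomorphism on $\X^\circ$. For a terminal $y$ put $\ell(y)=h(y)$. For a non-terminal $y$, let $\ell(y)$ be the maximum of $0$ and the numbers $h(w)-l$, taken over all walks of length $l$ from $y$ to a terminal $w$ that meet no other terminal. In this case $\ell(y)\le3$.

Every edge $(y,y')$ satisfies $\ell(y')\le\ell(y)+1$. For non-terminal $y$ this follows from the definition, and for terminal $y$ from the absence of steep threads. Consequently, a vertex $y$ reached after $i$ steps on a taut thread from $x$ has $\ell(y)=h(x)+i$. By Lemma~\ref{l-rise} this is also the height of $f(y)$.

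Extend $f$ by $c$ on the remaining terminals, and by $f(y)=u_{\ell(y)}$ on all other vertices. Now $h(f(y))=\ell(y)$ for every $y$. An edge $(y,y')$ is preserved if $\ell(y')\le\ell(y)$ or if $f(y)=u_{\ell(y)}$. Otherwise $\ell(y')=\ell(y)+1$, and $y$ is either a terminal of ordinary colour or an interior vertex of a taut thread. So there is a possibly empty walk of length $\ell(y)-h(x)$ from a terminal $x$ of ordinary colour to $y$. As $\ell(y')\ge1$, there is also a possibly empty walk of length $h(w)-\ell(y')$ from $y'$ to a terminal $w$. These walks, joined by $(y,y')$, form a taut thread. Hence the edge belongs to $\X^\circ$ and is preserved.
\end{proof}

Suppose that no thread is steep and that all terminals of $\X^\circ$ have ordinary colours. Both conditions are necessary for an extension. We call $\ell(y)$ the \emph{height} of $y\in\X^\circ$. Every edge of $\X^\circ$ raises the height by one, and non-terminals have height $1$, $2$ or $3$. Working downwards, we attach a graph $\Gamma(y)$ to each $y\in\X^\circ$ of positive height.
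\begin{itemize}
\item For a terminal, $\Gamma(y)$ is the pattern of its colour.
\item For a non-terminal of height $3$, it is the complete graph on the colours of its out-neighbours in $\X^\circ$.
\item For a non-terminal of height $1$ or $2$, it is the union of the graphs of its out-neighbours in $\X^\circ$.
\end{itemize}

\begin{lemma}\label{l-pattern}
Under these assumptions, the precolouring extends to a homomorphism from $\X$ to $\HH$ if and only if the following hold.
\begin{itemize}
\item[\textup{(C1)}] Every $\Gamma(y)$ is a pattern, and $\Gamma(y')\subseteq\Gamma(y)$ for every edge $(y,y')$ of $\X^\circ$ with $y$ of positive height.
\item[\textup{(C2)}] There are labels $b(y)\in B$ for the vertices of $\X^\circ$ of height $0$ or $1$, and $\mathbf a(y)\in B^k$ for those of height $2$, which agree with the colours of the terminals and satisfy the following for each edge $(y,y')$ of $\X^\circ$ with $\Gamma(y')$ full. If $y$ has height $0$ and $\Gamma(y')$ triggers $\theta_\forall$, then $b(y)=b(y')$. If $y$ has height $1$, then $\theta(b(y),\mathbf a(y'))$ holds for every $\theta$ that $\Gamma(y)$ triggers.
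\end{itemize}
\end{lemma}
\begin{proof}
By Lemma~\ref{l-taut} we may work in $\X^\circ$. If (C1) and (C2) hold, send each non-terminal $y$ to the ordinary vertex of its height with pattern $\Gamma(y)$ and, where applicable, the given label. This is a homomorphism by (E0)--(E3).

Conversely, a homomorphism sends every $y$ to an ordinary vertex of the same height. By downward induction, the pattern of that vertex contains $\Gamma(y)$, with equality for terminals. This gives (C1). A pattern that is full, or that triggers a rule, still does so when enlarged. Hence the labels of the images satisfy (C2).
\end{proof}

\begin{corollary}\label{c-ret}
$\CSP^c(\HH)$ reduces in logspace to $\CSP^c(\B)$.
\end{corollary}
\begin{proof}
Steep and taut threads have length at most four. So in logspace we can test the two assumptions and (C1), and compute the graphs $\Gamma(y)$. Condition (C2) is an instance of $\CSP^c(\B)$.
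\end{proof}

\subsection{From the Template to the Digraph}

\begin{proposition}\label{p-forward}
$\QCSP(\B)$ reduces in logspace to $\QCSP(\HH)$, and $\CSP^c(\B)$ reduces in logspace to $\CSP^c(\HH)$.
\end{proposition}
\begin{proof}
Let $\psi$ be an instance of $\QCSP(\B)$. For a rule $\theta$, let $C_\theta$ be the cycle $1,2,\ldots,\lambda(\theta)$. We build a sentence $\phi$ whose universal variables are those of $\psi$ together with new variables $w_1,\ldots,w_n$ and $x_0$. It has the following existential variables and atoms.
\begin{itemize}
\item For $i\in[n]$, a variable $p_i$ with $E(p_i,w_i)$. For $i<j$, a variable $p_{ij}$ with $E(p_{ij},w_i)$ and $E(p_{ij},w_j)$.
\item For each rule $\theta$, a variable $q_\theta$ with $E(q_\theta,p_{ij})$ for every edge $ij$ of $C_\theta$.
\item A variable $z_v$ for each variable $v$ of $\psi$, and a variable $z_\alpha$ for each atom $\alpha$ of $\psi$. Each of these has an edge to every $p_i$.
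\end{itemize}
A \emph{connector of type $\theta$ from $x$ to $Z$} is a new existential variable $y$ with the atoms $E(x,y)$, $E(y,q_\theta)$ and $E(y,z)$ for all $z\in Z$. We add these connectors:
\begin{itemize}
\item for existential $v$, one of type $\theta_\exists$ from $x_0$ to $\{z_v\}$;
\item for universal $v$, one of type $\theta_\forall$ from $v$ to $\{z_v\}$;
\item for an atom $\alpha=R(v_1,\ldots,v_p)$, one of type $\theta_R$ from $x_0$ to $\{z_\alpha\}$, and for each $i\in[p]$ one of type $\theta_i$ from $x_0$ to $\{z_\alpha,z_{v_i}\}$.
\end{itemize}
The prefix of $\phi$ starts with $\forall w_1\ldots w_nx_0$. It continues as that of $\psi$, with $\exists z_v$ in place of $\exists v$. All remaining variables are quantified last.

Suppose $\phi$ has a winning strategy. Give $w_1,\ldots,w_n$ distinct tops, give $x_0$ a fixed value in $B$, and let $\sigma$ be any play for $\psi$. Apply Lemma~\ref{l-rise} to the walks of length four through the connectors. Every $z_v$ and $z_\alpha$ goes to an ordinary vertex of $V_2$ with a full pattern. A connector of type $\theta$ goes to an ordinary vertex of $V_1$ whose pattern is full and contains a copy of $C_\theta$. By (E1), the label of $z_v$ is a constant tuple $(\beta(v),\ldots,\beta(v))$. By (E0), $\beta(v)=\sigma(v)$ for universal $v$. For $\alpha=R(v_1,\ldots,v_p)$, (E1) shows that the first $p$ entries of the label of $z_\alpha$ are $\beta(v_1),\ldots,\beta(v_p)$ and form a tuple of $R$. For existential $v$, the value $\beta(v)$ depends only on earlier universal variables. So $\psi$ has a winning strategy.

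Now suppose $\psi$ has a winning strategy, and consider any play for $\phi$. Replace the values outside $B$ of the universal variables of $\psi$ by a fixed $b_0\in B$. The strategy for $\psi$ then yields a satisfying assignment $\beta$. Let $s_i$ be the value of $w_i$ if this is a top, and a fixed top otherwise. For a graph $\Delta$ on a subset of $[n]$, let $s(\Delta)$ be its image under $i\mapsto s_i$, with loops deleted. This is a pattern. Let $I$ be the edgeless graph on $[n]$. We make the following choices, with all unspecified labels and entries equal to $b_0$.
\begin{itemize}
\item Send $p_i$ and $p_{ij}$ to the vertices of $V_3$ that are the complete graphs on $\{s_i\}$ and $\{s_i,s_j\}$.
\item Send $q_\theta$ to $V_2$, with pattern $s(C_\theta)$.
\item Send $z_v$ and $z_\alpha$ to $V_2$, with pattern $s(I)$. The label of $z_v$ is $(\beta(v),\ldots,\beta(v))$. For $\alpha=R(v_1,\ldots,v_p)$, the label of $z_\alpha$ begins with $\beta(v_1),\ldots,\beta(v_p)$.
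\item Send a connector of type $\theta$ to $V_1$, with pattern $s(C_\theta\cup I)$. If it has an edge to some $z_v$, its label is $\beta(v)$.
\end{itemize}
These choices respect the order of quantification, and all required inclusions of patterns hold. The atoms entering $w_i$ hold by (E3) if its value is a top, and by height otherwise. An atom leaving a universal variable holds automatically if the value of that variable is not in $B$. It remains to check the conditions on labels in (E0) and (E1). If the $s_i$ are not distinct, no pattern we used is full and there is nothing to check. If they are distinct, the pattern of a connector contains exactly one cycle, so it triggers only its own type. The pattern of $q_\theta$ is not full, since $\lambda(\theta)<n$. The remaining conditions hold by the choice of labels. Hence $\phi$ is true.

For $\CSP^c(\B)$ use the same atoms, with the precoloured variables in the role of the universal ones. Keep their colours, precolour the $w_i$ by distinct tops and precolour $x_0$ by $b_0$. Both arguments apply to this single play.
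\end{proof}

\subsection{From the Digraph to the Template}

Let $\phi$ be an equality-free instance of $\QCSP(\HH)$. We view its atoms as the edges of a digraph on its variables. A \emph{link} is a walk of positive length whose ends are universal and whose interior variables are existential. A link ending in $w$ is \emph{early} if one of its interior variables is quantified before $w$. An \emph{obstruction} is any of the following.
\begin{itemize}
\item[(O1)] A link of length at most three with distinct ends.
\item[(O2)] An early link of length at most four.
\item[(O3)] A family of $n+1$ links of length four that begin with the same edge $(x,y)$ and end in distinct variables, all different from $x$.
\end{itemize}

\begin{lemma}\label{l-obs}
If $\phi$ has an obstruction, then $\phi$ is false.
\end{lemma}
\begin{proof}
Suppose $\phi$ has a winning strategy. For (O1), give the first variable of the link a value in $B$ and the last a value in $S$. This contradicts Lemma~\ref{l-rise}.

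For (O2), let the link end in $w$ and let its interior variable $y$ precede $w$. Let $\sigma$ give the same value $b\in B$ to all universal variables. For $s\in S$, let $\sigma_s$ be obtained from $\sigma$ by changing the value of $w$ to $s$. The strategy gives $y$ the same value $v$ against all these plays. Follow the link as far as $y$ using $\sigma$, and from $y$ onwards using $\sigma_s$. This gives a walk of length at most four from $b$ through $v$ to $s$. By Lemma~\ref{l-rise}, $v$ is ordinary and its pattern contains $s$. This holds for every $s\in S$, but no pattern contains all tops.

For (O3), give $x$ a value in $B$ and map the $n+1$ other ends onto $S$. Then $y$ goes to an ordinary vertex whose pattern contains all tops, which is again impossible.
\end{proof}

Let $W$ be a set of $n$ universal variables. An existential variable $y$ is \emph{$W$-low} if there is a universal $x\notin W$ such that, for every $w\in W$, the edge $(x,y)$ begins a link of length four to $w$. An existential variable $z$ is \emph{$W$-high} if for every $w\in W$ there is an existential $v$ with atoms $E(z,v)$ and $E(v,w)$. For $W$-low $y$, let $\Gamma_W(y)$ be the graph on $W$ in which distinct $w,w'$ are adjacent if there are existential $z,v$ with atoms $E(y,z)$, $E(z,v)$, $E(v,w)$ and $E(v,w')$.

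We define a sentence $\psi_W$ over $\B$. Its prefix is that of $\phi$, with each existential $y$ replaced by $k+1$ existential variables $b_y,\mathbf a_y$. For every $W$-low $y$ it has the following conjuncts:
\begin{itemize}
\item $x=b_y$ for each universal $x\notin W$ with $E(x,y)$, provided that $\Gamma_W(y)$ triggers $\theta_\forall$;
\item $\theta(b_y,\mathbf a_z)$ for each $W$-high $z$ with $E(y,z)$ and each $\theta$ that $\Gamma_W(y)$ triggers.
\end{itemize}

\begin{lemma}\label{l-sound}
If $\phi$ is true, then every $\psi_W$ is true.
\end{lemma}
\begin{proof}
Fix an injection $\mu:W\to S$. Given a play for $\psi_W$, replace its values on $W$ by $\mu$ and run a winning strategy for $\phi$. Let $b_y$ be the label of the value of $y$ if that value is an ordinary vertex of $V_1$, and let $\mathbf a_y$ be its label if it is an ordinary vertex of $V_2$. Use fixed values in all other cases. This defines a strategy for $\psi_W$.

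Let $y$ be $W$-low. By Lemma~\ref{l-rise}, it goes to an ordinary vertex of $V_1$ whose pattern contains $\mu(\Gamma_W(y))$. That pattern is full and triggers every rule that $\Gamma_W(y)$ triggers. Likewise, every $W$-high $z$ with $E(y,z)$ goes to an ordinary vertex of $V_2$ with a full pattern. Now (E0) and (E1) give the conjuncts of $\psi_W$.
\end{proof}

\begin{lemma}\label{l-complete}
If $\phi$ has no obstruction and every $\psi_W$ is true, then $\phi$ is true.
\end{lemma}
\begin{proof}
Let $\X$ be the unfolding of $\phi$. We apply Lemma~\ref{l-pattern}. Every thread of $\X$ projects to a link. Consider a thread of length at most four whose ends have different colours. Its link is not early, by (O2). So by $(\dagger)$ the link has distinct ends, and by (O1) it has length four. It follows that no thread is steep, and that every taut thread has length four and runs from a colour in $B$ to a colour in $S$. In particular, all terminals of $\X^\circ$ have ordinary colours.

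For a non-terminal node $\eta$ of $\X^\circ$, let $W(\eta)$ be the set of variables in which the taut threads through $\eta$ end. Let $\eta=y^\sigma$ have height $1$. Choose an in-neighbour of $\eta$ in $\X^\circ$, belonging to the universal variable $x$. Every taut thread through $\eta$ remains taut when made to start at this neighbour. So $x\notin W(\eta)$, and for each $w\in W(\eta)$ the edge $(x,y)$ begins a link of length four to $w$. By (O3), $|W(\eta)|\le n$. By (O2), the interior variables of these links are quantified after $w$. Hence $\eta$ records the value $\sigma(w)$, and by $(\dagger)$ every taut thread through $\eta$ that ends in $w$ ends with colour $\sigma(w)$. Therefore
\[
V(\Gamma(\eta))=\sigma(W(\eta)).
\]
This set has at most $n$ elements, so $\Gamma(\eta)$ is a pattern. The graph of every other non-terminal is contained in that of a node of height $1$. No edge of $\X^\circ$ leaves a terminal of positive height. Thus (C1) holds.

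Suppose that $\Gamma(\eta)$ is full, and write $W=W(\eta)$. Then $|W|=n$, the play $\sigma$ is injective on $W$, and $y$ is $W$-low. By projecting the walks that give rise to the edges of $\Gamma(\eta)$, we obtain $\Gamma(\eta)\subseteq\sigma(\Gamma_W(y))$. So $\Gamma_W(y)$ triggers every rule that $\Gamma(\eta)$ triggers.

Suppose next that $\zeta$ is a node of height $2$, belonging to the variable $z$, with $\Gamma(\zeta)$ full. Let $\eta=y^\sigma$ be any in-neighbour of $\zeta$ in $\X^\circ$. Then $\Gamma(\eta)$ is full and $W(\zeta)\subseteq W(\eta)$. Since $\sigma(W(\zeta))=V(\Gamma(\zeta))$ has $n$ elements, $W(\zeta)=W(\eta)$. Moreover, $z$ is $W(\eta)$-high.

Fix a winning strategy for each $\psi_W$. For a play $\sigma$, let $\bar\sigma$ be obtained by replacing all values outside $B$ by a fixed $b_0\in B$. If $\eta=y^\sigma$ has height $1$ and $\Gamma(\eta)$ is full, let $b(\eta)$ be the value that the strategy for $\psi_{W(\eta)}$ gives to $b_y$ against $\bar\sigma$. If $\zeta=z^\sigma$ has height $2$ and $\Gamma(\zeta)$ is full, define $\mathbf a(\zeta)$ from $\mathbf a_z$ and $\psi_{W(\zeta)}$ in the same way. These labels are well defined, because they depend only on the part of $\sigma$ recorded in the node. Label the other non-terminals arbitrarily.

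We check (C2). The two ends of any edge can be written with a common play $\sigma$. Take an edge $(x^\sigma,y^\sigma)$ of $\X^\circ$ from height $0$, such that $\Gamma(y^\sigma)$ is full and triggers $\theta_\forall$. Put $W=W(y^\sigma)$. Then $\sigma(x)\in B$ and $x\notin W$, so $x=b_y$ is a conjunct of $\psi_W$. Hence $b(y^\sigma)=\bar\sigma(x)=\sigma(x)$. Now take an edge $(y^\sigma,z^\sigma)$ of $\X^\circ$ from height $1$, with $\Gamma(z^\sigma)$ full. Both labels come from the same strategy, for $W=W(y^\sigma)=W(z^\sigma)$, against the same play $\bar\sigma$. For every $\theta$ that $\Gamma(y^\sigma)$ triggers, $\theta(b_y,\mathbf a_z)$ is a conjunct of $\psi_W$. So (C2) holds, the precolouring extends, and $\phi$ is true.
\end{proof}

\begin{proposition}\label{p-back}
$\QCSP(\HH)$ reduces in logspace to $\QCSP(\B)$.
\end{proposition}
\begin{proof}
Remove equalities and search for an obstruction. Obstructions have bounded size, so this takes logarithmic space. If either step shows the sentence to be false, output $\forall x\forall x'\,x=x'$. Otherwise, by Lemmas~\ref{l-sound} and~\ref{l-complete}, it is true exactly when all the $\psi_W$ are true. As $n$ is constant, there are polynomially many of these, each computable in logspace. Their conjunction becomes a single prenex sentence when we rename their existential variables apart and share their universal variables.
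\end{proof}

Corollary~\ref{c-ret} and Propositions~\ref{p-forward} and~\ref{p-back} now give the result of this section.

\begin{corollary}\label{c-univ}
For every template $\B$, the problems $\QCSP(\HH(\B))$ and $\QCSP(\B)$ are logspace equivalent, and so are $\CSP^c(\HH(\B))$ and $\CSP^c(\B)$.
\end{corollary}

\section{The Proof of the Duality and Surjective Cases}\label{s-id}

A \emph{sorted algebra} $\AAA$ consists of disjoint non-empty finite sets $A_0,\ldots,A_t$, with $|A_0|\ge2$, and finitely many operations $f:A_{i_1}\times\cdots\times A_{i_p}\to A_j$ with $p\ge1$ and $j\ge1$. A \emph{circuit} over $\AAA$ has input gates of sort $0$. Each further gate applies an operation to earlier gates of the appropriate sorts. An \emph{identity} is a pair of gates of the same sort, and it \emph{holds} if they compute the same function of the inputs. The problem $\Id(\AAA)$ takes a circuit and a list of identities, and asks whether all of them hold.

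\begin{proposition}\label{p-id}
For every sorted algebra $\AAA$ there is a template $\B$ such that $\QCSP(\B)$ and $\Id(\AAA)$ are polynomial-time many-one equivalent and $\CSP^c(\B)$ is in \PP.
\end{proposition}
\begin{proof}
Let $B=A_0\cup\cdots\cup A_t\cup\{\bot\}$. For each operation $f$ as above we introduce a relation $R_f$, whose positions have sorts $i_1,\ldots,i_p,j$. It consists of the tuples $(a_1,\ldots,a_p,a)$ such that
\begin{itemize}
\item every position of sort $i\ge1$ holds an element of $A_i\cup\{\bot\}$, and
\item if $(a_1,\ldots,a_p)\in A_{i_1}\times\cdots\times A_{i_p}$, then $a=f(a_1,\ldots,a_p)$.
\end{itemize}
These relations are preserved by the semilattice operation that sends every pair of distinct elements to $\bot$. So $\CSP^c(\B)$ is in \PP\ by Lemma~\ref{l-semi}. Fix a default value $a_0\in A_0$.

Given an instance of $\Id(\AAA)$, quantify the inputs universally and then the other gates existentially. Write an atom $R_f$ for each non-input gate and an equality for each identity. A play inside $A_0$ forces the values of all gates, so the identities hold if the sentence is true. Conversely, if they hold, we win by replacing values outside $A_0$ by $a_0$ and evaluating the circuit.

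Now let $\phi$ be an equality-free instance of $\QCSP(\B)$. If a universal variable occurs in a position of positive sort, then $\phi$ is false, so assume this does not happen. We build a circuit and attach gates $g_v$ to some variables $v$. Each universal variable receives its own input gate. Call an atom $R_f(v_1,\ldots,v_p,v)$ \emph{live} if each $v_l$ has a gate of sort $i_l$. When an atom becomes live, add the gate $f(g_{v_1},\ldots,g_{v_p})$, and attach it to $v$ if $v$ has no gate yet. Continue until no further atom becomes live.

Under a winning strategy and a play inside $A_0$, every variable with a gate takes the value of that gate. Hence the following conditions are necessary for $\phi$ to be true.
\begin{itemize}
\item[(a)] A variable with a gate of sort $j\ge1$ occurs only in positions of sort $0$ or $j$.
\item[(b)] The gate of each live atom $R_f(v_1,\ldots,v_p,v)$ computes the same function as $g_v$.
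\item[(c)] No $g_v$ depends on a universal variable quantified after $v$.
\end{itemize}
They are also sufficient. Given a play, replace its values outside $A_0$ by $a_0$. Give each existential variable the value of its gate, or $\bot$ if it has none. This is a strategy by (c), and it respects the sorts of positions by (a). Live atoms hold by (b). An atom that is not live has an existential argument whose value is outside the required sort, so it holds too.

We can check (a) directly. Condition (b) is a list of identities. So is (c): compare $g_v$ with a copy of itself in which the inputs quantified after $v$ are replaced by new inputs.
\end{proof}

We apply this twice. In both applications the sorts prevent a circuit from asking anything harder than the intended question.

\begin{proposition}\label{p-dual}
There is a sorted algebra $\AAA$ such that $\Id(\AAA)$ and \Dual\ are polynomial-time many-one equivalent.
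\end{proposition}
\begin{proof}
Take six copies of $\{0,1\}$, named \emph{input} (sort $0$), \emph{term}, \emph{dnf}, \emph{clause}, \emph{cnf} and \emph{out}. The operations are $\wedge$ on \emph{term} and on \emph{cnf}, $\vee$ on \emph{clause} and on \emph{dnf}, and the identity maps
\[
\textit{input}\to\textit{term}\to\textit{dnf}\to\textit{out},\qquad
\textit{input}\to\textit{clause}\to\textit{cnf}\to\textit{out}.
\]
An instance of \Dual\ is trivial if either formula is constant. Otherwise it translates directly into one identity of sort \emph{out}.

Conversely, a gate of sort \emph{term} computes the conjunction of a set of inputs, and a gate of sort \emph{dnf} computes the disjunction of a set of \emph{term} gates. The other branch is dual. So in polynomial time we obtain a monotone DNF or CNF for every gate. Two monotone DNFs are equivalent exactly when every term of each contains a term of the other, and likewise for CNFs. We check these identities directly. What remains is a list of instances of \Dual.

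To merge two instances $(D_1,C_1)$ and $(D_2,C_2)$, take new variables $p,q$ and put
\[
D=(p\wedge q)\vee(p\wedge D_1)\vee(q\wedge D_2),\qquad
C=(p\vee q)\wedge(q\vee C_1)\wedge(p\vee C_2),
\]
distributing $p$ and $q$ over the terms and clauses. If $p=q$, both formulas equal $p$. For $(p,q)=(1,0)$ they become $D_1$ and $C_1$, and for $(p,q)=(0,1)$ they become $D_2$ and $C_2$. So $(D,C)$ is a yes-instance exactly when both given instances are. Merging adds one term and one clause, and lengthens each of the others by one variable. The whole list can therefore be merged in polynomial time.
\end{proof}

For the surjective CSP we add a coordinate which forces the two sides of an identity to contain the same atoms. The idea is familiar from identities in Rees matrix semigroups, which record the pairs of adjacent letters in a word \cite{SS06}.

\begin{proposition}\label{p-surj}
For every template $\B$ there is a sorted algebra $\AAA$ such that $\Id(\AAA)$ and $\SCSP(\B)$ are polynomial-time Turing equivalent.
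\end{proposition}
\begin{proof}
After adding the unary relation $B$ to the template, we may assume that every variable of an instance occurs in an atom. Let $P$ be the set of pairs $(R,i)$, where $i$ is a position of the relation $R$. The sorts are
\[
A_0=B\times2^P,\qquad A_1=(2^B\cup\{\mathit{fail}\})\times\{0,1\},\qquad A_2=\{0,1\}^2.
\]
For a $p$-ary relation $R$, the operation $f_R:A_0^p\to A_1$ sends $((b_1,P_1),\ldots,(b_p,P_p))$ to $(T,e)$. Here $T=\{b_1,\ldots,b_p\}$ if $(b_1,\ldots,b_p)\in R$, and $T=\mathit{fail}$ otherwise. The bit $e$ is $1$ exactly when $(R,i)\in P_i$ for all $i\in[p]$. A binary operation on $A_1$ sends $(T,e)$ and $(T',e')$ to $(T\cup T',e\vee e')$, where $\mathit{fail}$ absorbs every set. Finally, there are two maps from $A_1$ to $A_2$. We set $\mathit{zero}(T,e)=(0,e)$, and $\mathit{onto}(T,e)=(d,e)$, where $d=1$ exactly when $T=B$.

A gate of sort $1$ is built from a non-empty set $I$ of atoms on the input variables. This set can be found in polynomial time, and it determines the function of the gate. The first coordinate is the set of values taken by the variables of $I$ if the $B$-components of the inputs satisfy $I$, and is $\mathit{fail}$ otherwise.

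Conversely, the second coordinate determines $I$. Indeed, given an atom $\alpha=R(v_1,\ldots,v_p)$, assign to each input $v$ the set $\{(R,i):v_i=v\}$. Then the second coordinate is $1$ exactly when $\alpha\in I$.

An identity of sort $0$ holds only if its two gates coincide. An identity of sort $1$ or $2$ fails if its sides are built from different sets of atoms. If both are built from $I$, the identity holds automatically unless one side applies $\mathit{onto}$ and the other applies $\mathit{zero}$. In that case it holds exactly when $I$ has no surjective solution. This gives both reductions.
\end{proof}

\section{Final result and remarks}\label{s-con}\label{s-final}

We can now assemble the main theorem.

\begin{theorem}\label{t-main}
\mbox{}
\begin{enumerate}
\item For every template $\B$ there is a reflexive semicomplete digraph $\HH$ such that $\QCSP(\HH)$ is logspace equivalent to $\QCSP(\B)$, and $\CSP^c(\HH)$ is logspace equivalent to $\CSP^c(\B)$.
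\item For every template $\B$ there is a reflexive semicomplete digraph $\HH$ such that $\QCSP(\HH)$ is polynomial-time Turing equivalent to $\SCSP(\B)$.
\item There is a reflexive semicomplete digraph $\HH$ such that $\QCSP(\HH)$ is polynomial-time many-one equivalent to \Dual. This problem can be solved in time $N^{O(\tau(N))}$. Under ETH it cannot be solved in time $N^{o(\tau(N))}$, and it is neither \NP-hard nor \coNP-hard, even under Turing reductions.
\end{enumerate}
\end{theorem}
\begin{proof}
Part 1 is Corollary~\ref{c-univ}. The equivalences in parts 2 and 3 follow from it by Propositions~\ref{p-id}, \ref{p-dual} and~\ref{p-surj}. The time bounds of Lemma~\ref{l-dual} transfer, because $\tau(N^c)=O(\tau(N))$ for every constant $c$. If the problem in part 3 were \NP-hard or \coNP-hard, then 3-SAT could be solved in quasi-polynomial time, contrary to ETH.
\end{proof}

\begin{corollary}
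For each of \NP, \coNP, \DP, $\Theta_2^{\mathsf P}$, $\Pi_2^{\mathsf P}$ and \Pspace\ there is a reflexive semicomplete digraph whose QCSP is complete for that class. There is also one whose QCSP is \Pspace-complete while its retraction problem and surjective CSP are in \PP.
\end{corollary}
\begin{proof}
Apply part 1 of Theorem~\ref{t-main} to the templates of Lemma~\ref{l-known}. For the last statement use Lemma~\ref{l-semi} and the reduction from $\SCSP$ to $\CSP^c$.
\end{proof}

Theorem~\ref{t-main} settles the QCSP entry in the last row of Table~\ref{tab:context}. Both loops and double edges are needed for it, in view of the classifications in \cite{DMM17,LMMPSZ}. Each digraph $\HH(\B)$ has a vertex with edges to all vertices, and a vertex with edges from all vertices. For a reflexive tournament these two properties place the QCSP in \NL\ \cite{LMMPSZ}. The reductions of Section~\ref{s-univ} also preserve prefixes of the form $(\forall^*\exists^*)^j$, so the QCSP equivalence in part 1 holds for each of these bounded-alternation fragments as well.

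ETH is used only for the last sentence of Theorem~\ref{t-main}. Without it, parts 1 and 2 still show that a classification of the QCSP on reflexive semicomplete digraphs would classify all QCSPs and all surjective CSPs.

The authors of \cite{LMMPSZ} also asked about the surjective CSP on reflexive semicomplete digraphs, and we have not settled that question. Our construction does not preserve the complexity of the surjective CSP, because a surjective homomorphism must cover all the auxiliary vertices too. It would be interesting to know whether another construction does.

\end{document}
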